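# The hydrodynamic manifold of the hard-sphere Boltzmann equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the nonlinear hard-sphere Boltzmann equation on $\mathbb R^3$ has, near a Maxwellian, an exactly invariant $C^1$ manifold parametrized by the long-wave parts of density, momentum and energy. Every nearby solution converges to a trajectory on this manifold, exponentially fast on the scale of the mean free time. The Chapman–Enskog series is the asymptotic expansion of the manifold to all orders. The construction is uniform in the Knudsen number and covers the nonlinear Navier–Stokes regime below a fixed Reynolds number. There is no spectral gap, and we replace it by a limiting absorption principle.

## 1. Introduction

### 1.1. The problem and previous results

The Chapman–Enskog method and Bogolyubov's functional hypothesis assume that, after a few mean free times, the state of a gas is a function of its five hydrodynamic fields. McKean [McK] formulated this as a problem about invariant manifolds. Gorban and Karlin [GK, §1.1] present it as part of Hilbert's sixth problem and ask three questions.

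1. Does the kinetic equation have an invariant manifold parametrized by the hydrodynamic fields?
2. Do the equations on it have the Euler and Navier–Stokes–Fourier form?
3. Do general solutions approach it quickly and then follow it?

The best previous results are as follows.

* For *linearized* equations the manifold is a spectral subspace. See Ellis–Pinsky [EP] and Kogelbauer–Karlin [KK1, KK2].
* For the *nonlinear Boltzmann equation*, fluid equations are known to hold in the limit of zero Knudsen number [BU, GS, GT, GL], up to powers of the Knudsen number [Ca, Gu], or up to errors that decay algebraically in time [KMN]. Invariant manifolds are known for the steady one-dimensional problem [LY].
* Kogelbauer [Ko] recently constructed a nonlinear invariant family of positive states for a *BGK model that conserves only mass*. It is locally a $C^1$ manifold away from equilibrium, and the density is a local coordinate on part of it. That paper leaves open attraction, $C^1$ regularity at equilibrium and global density coordinates. It calls the full nonlinear Boltzmann equation "the principal longer-term goal".

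The general theories of inertial and slow manifolds [Ze, HK] require a spectral separation that fails here. We answer the three questions for hard spheres near equilibrium. To my knowledge, existence and attraction are both new even at a single fixed Knudsen number.

### 1.2. Results

Let $0<\varepsilon\le1$ be the Knudsen number. Consider

$$\varepsilon\partial_tF+v\cdot\nabla_xF=\varepsilon^{-1}\iint|v-v_*|(F'F'_*-FF_*)\,dv_*\,d\sigma,\qquad x,v\in\mathbb R^3.$$

With $M=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $F=M+\varepsilon\sqrt M f$, this becomes

$$\partial_tf=Bf+\varepsilon^{-1}\Gamma(f,f),\qquad B=\varepsilon^{-2}L-\varepsilon^{-1}v\cdot\nabla_x. \tag{1}$$

Here $L$ is the linearized collision operator on $\mathfrak h=L^2(dv)$, and $\Gamma$ is symmetric and bilinear. Let $\Pi$ be the orthogonal projection onto $\ker L=\operatorname{span}\{1,v,|v|^2\}\sqrt M$. The function $\Pi f$ encodes the five hydrodynamic fields. The phase space is the real Hilbert space
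$$X=(\dot H^{-1}\cap H^4)(\mathbb R^3_x;\mathfrak h).$$

For $\omega\in S^2$ write $\Pi=\sum_j\Pi_j(\omega)$, with $j\in\{+,-,e,s\}$. This is the orthogonal decomposition into the two sound waves, the entropy wave and the shear waves of the linearized Euler equations in direction $\omega$. Given constants $\kappa_j>0$, define the Fourier multiplier
$$\pi=\sum_j\mathbf 1_{\{\varepsilon|\xi|<\kappa_j\}}\Pi_j(\xi/|\xi|).$$
Thus $\pi f$ consists of the hydrodynamic fields of $f$, with wavelengths below a fixed multiple of the mean free path removed.

The *Chapman–Enskog series* is the unique formal series $\mathsf F[U]=\sum_{n\ge0}\varepsilon^n\mathsf F_n[U]$ of differential polynomials in $U=\Pi U$ such that $\mathsf F_0[U]=U$, $\Pi\mathsf F_n=0$ for $n\ge1$, and
$$L\mathsf F=\varepsilon\big(v\cdot\nabla\mathsf F-\Gamma(\mathsf F,\mathsf F)-D\mathsf F[U]\,\Pi(v\cdot\nabla\mathsf F)\big). \tag{2}$$
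Equation (2) expresses formal invariance under (1). The term $\mathsf F_1=L^{-1}\big((1-\Pi)v\cdot\nabla U-\Gamma(U,U)\big)$ gives the convective fluxes and the laws of Newton and Fourier.

**Theorem 1.** There are positive constants $\beta,\kappa_j,\delta_1,C$, independent of $\varepsilon$, such that for every $\varepsilon\in(0,1]$ there exist:

* a norm $\|\cdot\|_\varepsilon$ on $X$ with
$$\|f\|_X\le\|f\|_\varepsilon\le C\min\big\{\varepsilon^{-1}\|f\|_X,\ \|f\|_{H^4_x(\mathfrak h)}+\|f\|_{W^{3,1}_x(\mathfrak h)}\big\};\tag{3}$$
* an open, forward invariant set $\mathcal O_\varepsilon\supset\{\|f\|_\varepsilon\le\delta_1\}$ of data with global solutions;
* a $C^1$ map $\Phi_\varepsilon:\pi X\to X$ with $\Phi_\varepsilon(0)=0$ and $\pi\Phi_\varepsilon=\mathrm{id}$, which commutes with translations and is $C$-Lipschitz for $\|\cdot\|_\varepsilon$.

The manifold $\mathcal M_\varepsilon=\Phi_\varepsilon(\pi X)\cap\mathcal O_\varepsilon$ has the following properties.

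**(a) Exact hydrodynamics.** $\mathcal M_\varepsilon$ is forward invariant. The solution of (1) with datum $\Phi_\varepsilon(U_0)\in\mathcal M_\varepsilon$ is $\Phi_\varepsilon(U(t))$, where $U$ is the unique solution of the closed equation
$$\partial_tU+\varepsilon^{-1}\pi\big(v\cdot\nabla_x\Phi_\varepsilon(U)\big)=0,\qquad U(0)=U_0.\tag{4}$$

**(b) Exponential tracking.** Let $f$ solve (1) with $\|f(0)\|_\varepsilon\le\delta_1$. There is exactly one solution $\bar f$ on $\mathcal M_\varepsilon$ with $\|f(t)-\bar f(t)\|_\varepsilon=o(e^{-\beta t/\varepsilon^2})$ as $t\to\infty$. For all $t\ge0$,
$$\|f(t)-\bar f(t)\|_\varepsilon+\|f(t)-\Phi_\varepsilon(\pi f(t))\|_\varepsilon\le Ce^{-\beta t/\varepsilon^2}\|f(0)\|_\varepsilon.\tag{5}$$

**(c) Chapman–Enskog expansion.** Let $U$ be a Schwartz function of $x$ with values in $\ker L$, and suppose $\|U\|_{H^4}+\|U\|_{W^{3,1}}\le\delta_1/(2C)$. For every $n$, as $\varepsilon\to0$,
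$$\Big\|\Phi_\varepsilon(\pi U)-\sum_{l\le n}\varepsilon^l\mathsf F_l[U]\Big\|_X=O(\varepsilon^{n+1}).$$

By (3), part (b) applies to a fixed ball of $H^4\cap W^{3,1}$ for all $\varepsilon$. This is the regime in which (1) converges to the nonlinear incompressible Navier–Stokes–Fourier system [BU, GL]. By (5), the solutions of (4) that track these data have the same limit for $t>0$.

Some restriction on wavelengths is necessary.

**Proposition 2.** Fix $\varepsilon$. There is no map $\Psi$ from a neighborhood of $0$ in $\Pi X$ into $X$ that satisfies $\Psi(0)=0$ and $\Pi\Psi=\mathrm{id}$, commutes with translations, is differentiable at $0$, and has an image that is forward invariant near $0$.

Theorem 1 is a small-data result. The manifold depends on choices made in its construction, although by (c) its asymptotic expansion does not. We do not claim that its states satisfy $F\ge0$. By (5), a trajectory that tracks a nonnegative solution is nonnegative up to an exponentially small error.

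### 1.3. Method

We use the Lyapunov–Perron method at the rate $\gamma=\beta/\varepsilon^2$. The line $\operatorname{Re}z=-\gamma$ cuts through continuous spectrum, so the Green operator is unbounded on $L^2_{t,x}$. An argument as in Levinson's theorem would work if $\varepsilon^{-1}\|f\|_{L^1_tL^\infty_x}$ were small. That condition forces $f=O(\varepsilon)$, which loses the Navier–Stokes regime.

Instead we use that the modes with decay rate exactly $\gamma$ lie on spheres. The Green operator then satisfies local smoothing estimates of Kato and Agmon–Hörmander type [Ka, AH], and these gain exactly the missing factor $\varepsilon$. Its symbol is singular in codimension two, as in the Calderón problem [SU]. Our decomposition by distance to the singular set is inspired by [HT]. We then show that small Boltzmann solutions, including their sound waves, are admissible potentials for these estimates.

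## 2. Preliminaries

Implicit constants are independent of $\varepsilon$, of time intervals and of the later parameter $\delta$, unless stated otherwise. Let $\mathfrak h_\pm=L^2(\langle v\rangle^{\pm1}dv)$, with norms $|\cdot|_\pm$, and let $|\cdot|$ be the norm of $\mathfrak h$. Put $Y=H^4_x(\mathfrak h)$. Define $X_\pm$ and $Y_\pm$ by replacing $\mathfrak h$ with $\mathfrak h_\pm$. A *solution* is a distributional solution in $C_tX\cap L^2_{t,\rm loc}X_+$.

**The collision operator.** One has $L=-\nu+K$, where $\nu\simeq\langle v\rangle$ and $K$ is bounded on $L^2(\langle v\rangle^ndv)$ for each $n\ge0$ [Gr]. Moreover $\Pi\Gamma=0$, and
$$|\Gamma(f,g)|_-\lesssim|f||g|_++|f|_+|g|.\tag{6}$$
To see this standard bound, apply Cauchy–Schwarz. The square of the gain term is at most $\nu\iint|v-v_*||f'g'_*|^2dv_*d\sigma$. Now change variables $(v,v_*)\leftrightarrow(v',v'_*)$. The loss term is treated in the same way.

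Since $\langle v\rangle\le\langle v'\rangle\langle v_*'\rangle$, this argument also shows that $\Gamma$ is continuous on $\mathfrak h^\infty=\bigcap_nL^2(\langle v\rangle^ndv)$. So is $L^{-1}(1-\Pi)$, by iterating $f=\nu^{-1}(Kf-Lf)$.

The Leibniz rule and the embedding $L^1\cap L^2\subset\dot H^{-1}$ give
$$\|\Gamma(f,g)\|_{X_-}+\|\Gamma(f,g)\|_{W^{4,1}(\mathfrak h_-)}\lesssim\|f\|_Y\|g\|_{Y_+}+\|f\|_{Y_+}\|g\|_Y.\tag{7}$$

**The spectrum.** The symbol of $B$ is $\varepsilon^{-2}L_{\varepsilon\xi}$, where $L_k=L-ik\cdot v$. We use the following classical theorem ([EP]; see [Ge, Theorems 1 and 2]).

*There are $r_0,\sigma_0>0$ and, for $0<|k|\le r_0$, mutually annihilating projections $P_j(k)$ commuting with $L_k$, such that*
$$L_kP_j(k)=\lambda_j(|k|)P_j(k),\qquad \lambda_j(r)=ic_jr-d_jr^2+o(r^2),\qquad P_j(r\omega)=\Pi_j(\omega)+O(r).$$
*Here $d_j>0$, $c_\pm=\pm\sqrt{5/3}$ and $c_e=c_s=0$. With $P_*=1-\mathbf 1_{|k|\le r_0}\sum_jP_j$, one has $\|e^{tL_k}P_*(k)\|\lesssim e^{-\sigma_0t}$ on $\mathfrak h$, uniformly in $k$.*

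For small $r_0$, the functions $\lambda_j(r)$ and $P_j(r\omega):\mathfrak h_-\to\mathfrak h_+$ are smooth on $[0,r_0]\times S^2$. We recall why. The map $k\mapsto L_k$ is affine with values in the bounded operators $\mathfrak h_+\to\mathfrak h_-$. Hence the Riesz projection $\sum_jP_j(k):\mathfrak h_-\to\mathfrak h_+$ is analytic. It conjugates the slow part of $L_k$ to an analytic, $O(3)$-equivariant matrix $\tilde L(k)$ on $\ker L$, with $\tilde L(0)=0$. By symmetry, $\tilde L(r\omega)/r$ commutes with $\Pi_s(\omega)$ and is scalar on its range. On the complement it has three simple eigenvalues, also at $r=0$. This gives the smoothness. In particular,
$$|P_j(k)g|_+\lesssim|g|_-,\qquad |P_j(k)g|_+\lesssim|k||g|_-\quad\text{if }\Pi g=0.\tag{8}$$

**Parameters.** Decrease $r_0$ and $\sigma_0$ so that $r_0\le1$, $\sigma_0\le\inf\nu$, and $\operatorname{Re}\lambda_j'<0$ on $(0,r_0]$. Fix $\beta<\sigma_0/2$ so small that the equations $\operatorname{Re}\lambda_j(\kappa_j)=-\beta$ have solutions $\kappa_j<r_0/2$, and that $\sum_j\|P_j(r\omega)-\Pi_j(\omega)\|\le1/2$ for $r\le\max\kappa_j$. Put
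$$\gamma=\beta/\varepsilon^2,\qquad A=B+\gamma,\qquad P=\sum_j\mathbf 1_{\{\varepsilon|\xi|<\kappa_j\}}P_j(\varepsilon\xi),\qquad Q=1-P.$$

Choose $\psi,\tilde\psi\in C_c^\infty((0,r_0))$ with $\psi=1$ near every $\kappa_j$ and $\tilde\psi\psi=\psi$. Choose a smooth $\phi$ equal to $1$ near $0$ and supported in $[0,r_1]$, where $r_1\le r_0/16$ and $2r_1<\min\operatorname{supp}\psi$. Define
$$\Lambda=\phi(\varepsilon|\xi|)\sum_jP_j(\varepsilon\xi),\qquad \Sigma=\psi(\varepsilon|\xi|)\sum_jP_j(\varepsilon\xi).$$
Thus $\Lambda$ selects long hydrodynamic waves, and $\Sigma$ selects the modes whose decay rate is close to $\gamma$. The operators $P,\Lambda,\Sigma,\pi$ preserve real functions, because $\overline{L_k}=L_{-k}$ and $\kappa_+=\kappa_-$.

**Lemma 3.** Let $b\in\{0,\beta\}$. Consider $\partial_tu=\varepsilon^{-2}(L_k+b)u+\varepsilon^{-1}g$ on the range of $P_*(k)$, or on the range of $P_j(k)$ when $\operatorname{Re}\lambda_j+b\le-c<0$. On $[t_0,\infty)$,
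$$\|u\|_{L^\infty\mathfrak h}+\varepsilon^{-1}\|u\|_{L^2\mathfrak h_+}\lesssim_c|u(t_0)|+\|g\|_{L^2\mathfrak h_-}.$$
The same bound holds backward in time on the range of $P_j(k)$ when $\operatorname{Re}\lambda_j+b\ge c$.

*Proof.* Rescale time so that $\varepsilon=1$. On the range of $P_j$ the equation is scalar and the claim follows from (8).

For $P_*$, let $u_1$ solve the same problem with $K$ removed. The energy identity gives the bound for $u_1$. Then $u=P_*u_1+u_2$, where
$$u_2(t)=\int_{t_0}^te^{(t-s)(L_k+b)}P_*Ku_1(s)\,ds.$$
Exponential decay bounds $u_2$ in $L^\infty\mathfrak h\cap L^2\mathfrak h$. Its energy identity then bounds it in $L^2\mathfrak h_+$. ∎

## 3. A limiting absorption principle

Call $W(t,x)\ge0$ a *weight* if it has one of the following four types, where $R\ge\varepsilon$ and $x_0\in\mathbb R^3$ are arbitrary.

* **(T)** $W=W(t)$ and $\int W\,dt\le\varepsilon$.
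* **(L)** $\|W\|_{L^2_tL^3_x}\le\varepsilon$.
* **(S)** $W=R^{-1}\mathbf 1_{\{|x-x_0|\le R\}}$.
* **(A)** $W\le R^{-1}$ and $\int W(t,x)\,dt\le\varepsilon R/(R+|x-x_0|)$ for all $x$.

Type (S) will majorize non-propagating waves, and type (A) acoustic waves. Define
$$\|u\|_{\mathcal K}^2=\sup_W\frac1\varepsilon\iint W|u|^2,\qquad \|F\|_{\mathcal K'}=\sup_{\|u\|_{\mathcal K}\le1}\iint|F||u|,\qquad \|V\|_{\mathcal V}=\sup_{\|u\|_{\mathcal K}\le1}\frac1\varepsilon\iint|V||u|^2.$$

These norms are translation invariant and monotone in the modulus. They obey Fatou's lemma and Minkowski's integral inequality. Functions defined on a time interval are extended by zero. For functions of $(t,x,v)$, the norms are applied to $|\cdot|_+$.

Every weight satisfies $\|W\|_{\mathcal V}\le1$. Types (T) and (L) and Cauchy–Schwarz give
$$\begin{gathered}\|u\|_{L^\infty L^2},\ \|u\|_{L^4L^3}\le\|u\|_{\mathcal K},\qquad\|F\|_{\mathcal K'}\le\|F\|_{L^1L^2},\\ \|V\|_{\mathcal V}\le\varepsilon^{-1}\|V\|_{L^2L^3},\qquad \varepsilon^{-1}\|Vu\|_{\mathcal K'}\le\|V\|_{\mathcal V}\|u\|_{\mathcal K}.\end{gathered}\tag{9}$$

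Let $G_j(t)$ be the scalar Fourier multiplier
$$\tilde\psi(r)\,e^{t(\lambda_j(r)+\beta)/\varepsilon^2}\big(\mathbf 1_{\{t\ge0,\ r>\kappa_j\}}-\mathbf 1_{\{t<0,\ r<\kappa_j\}}\big),\qquad r=\varepsilon|\xi|.$$
For $F\in L^2_{t,x}$, the time convolution $G_j*F$ is defined for almost every $\xi$. Put $\mathcal D=L^2_{t,x}\cap L^{4/3}_tL^{3/2}_x$.

**Proposition 4.** For $h\in L^2$ and $F\in\mathcal D$, one has $G_j*F\in C_0(\mathbb R;L^2)$ and
$$\|G_j(\cdot)h\|_{\mathcal K}\lesssim\|h\|_{L^2},\qquad \|G_j*F\|_{\mathcal K}\lesssim\|F\|_{\mathcal K'}.$$
The same holds for functions with values in a Hilbert space.

*Proof.* The map $W\mapsto\varepsilon W(\varepsilon^2t,\varepsilon x)$ identifies the weights with those for $\varepsilon=1$. Under this change of variables $\mathcal K$ scales like $L^\infty L^2$, and $\mathcal K'$ like $L^1L^2$. So we take $\varepsilon=1$ and drop the index $j$. The proof is the same for Hilbert-valued functions.

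The space-time symbol of $G$ is $\tilde\psi(r)/p$, where $p=i\tau-\lambda(r)-\beta$. Put $\tau_0=\operatorname{Im}\lambda(\kappa)$. On $\operatorname{supp}\tilde\psi$,
$$|p|\simeq|\tau-\tau_0|+|r-\kappa|.$$

For $r\simeq1$ let $E_ra(x)=\int_{S^2}e^{irx\cdot\omega}a(\omega)\,d\omega$. The trace inequality [AH] and the Stein–Tomas theorem [St] state that, for every ball $B_R$ of radius $R$,
$$R^{-1/2}\|E_ra\|_{L^2(B_R)}+\|E_ra\|_{L^4(\mathbb R^3)}\lesssim\|a\|_{L^2(S^2)}.\tag{10}$$
Suppose that $\hat h$ is supported where $r\in\operatorname{supp}\tilde\psi$ and $|r-\kappa|\le2\mu$. Integrating (10) in $r$ and interpolating with $L^2$ gives
$$\|h\|_{L^2(B_R)}^2\lesssim\min(R\mu,1)\|h\|_2^2,\qquad\|h\|_3\lesssim\min(\mu,1)^{1/3}\|h\|_2.\tag{11}$$

*Step 1: dyadic bounds.* For $\mu\in2^{\mathbb Z}$, let $\Delta_\mu$ be the space-time Fourier projection onto
$$\{r\in\operatorname{supp}\tilde\psi,\quad\mu\le|\tau-\tau_0|+|r-\kappa|<2\mu\}.$$
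Put $\alpha_\mu(W)=\mu^{-1/2}\|W^{1/2}\Delta_\mu\|_{L^2\to L^2}$. We claim that
$$\sup_\mu\alpha_\mu(W)\lesssim1\ \text{ for all weights},\qquad \sum_\mu\alpha_\mu(W)\lesssim1\ \text{ for types (L) and (A)}.\tag{12}$$

Let $u=\Delta_\mu u$ with $\|u\|_2=1$. For type (T), use Bernstein's inequality in $t$. For type (S), use (11). For type (L), the two together give
$$\mu^{-1/2}\|u\|_{L^4L^3}\lesssim\min(\mu^{1/12},\mu^{-1/4}).\tag{13}$$

For type (A), the bound $W\le1/R$ gives $\alpha_\mu^2\le(R\mu)^{-1}$. On the other hand, Bernstein's inequality in $t$ at each $x$, followed by (11), gives
$$\iint W|u|^2\lesssim\mu\int\frac{R\,\|u(\cdot,x)\|^2_{L^2_t}}{R+|x-x_0|}\,dx\lesssim\mu\sum_{n\ge0}2^{-n}\min(2^nR\mu,1)\lesssim\mu(R\mu)^{1/2}.$$
So $\alpha_\mu^2\lesssim\min\{(R\mu)^{1/2},(R\mu)^{-1}\}$. This proves (12).

By (13) and its dual, $\sum_\mu\Delta_\mu(G*F)$ converges absolutely in $C_0L^2\cap L^4L^3$ when $F\in\mathcal D$. The same holds for the adjoint operator. This proves $G*F\in C_0L^2$, and it justifies Plancherel's formula in the pairings below.

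*Step 2: the homogeneous estimate.* For type (T), use $\|G(t)\|_{L^2\to L^2}\lesssim1$. For types (L) and (A), use (12) and $\|\Delta_\mu G(\cdot)h\|_2\lesssim\mu^{-1/2}\|h\|_2$. For type (S), (10) gives
$$R^{-1/2}\|G(t)h\|_{L^2(B_R)}\lesssim\int_{\operatorname{supp}\tilde\psi} e^{-c|t||r-\kappa|}\,\|\hat h(r\,\cdot)\|_{L^2(S^2)}\,dr.$$
The Laplace transform is bounded on $L^2(0,\infty)$, so the right side has $L^2_t$ norm $\lesssim\|h\|_2$.

*Step 3: pairs of weights.* We show that
$$|\langle G*(W_1^{1/2}h_1),W_2^{1/2}h_2\rangle|\lesssim\|h_1\|_{L^2_{t,x}}\|h_2\|_{L^2_{t,x}}\tag{14}$$
whenever the functions $W_i^{1/2}h_i$ are bounded and compactly supported.

The constant in (14) is $\lesssim\sum_\mu\alpha_\mu(W_1)\alpha_\mu(W_2)$. By (12), this settles every pair that contains a weight of type (L) or (A).

If $W_1$ has type (T), then $\|W_1^{1/2}h_1\|_{L^1L^2}\le\|h_1\|_2$, and (14) follows from Step 2 and Minkowski's inequality. If $W_2$ has type (T), apply the same argument to the adjoint.

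It remains to treat two weights of type (S), with radii $R_1,R_2\ge1$. They do not depend on $t$, so we may fix $\tau\ne\tau_0$. Put
$$b=-\lambda'(\kappa)/(2\kappa),\qquad z=\kappa^2-i(\tau-\tau_0)/b.$$
Then $\operatorname{Re}b>0$, $z\notin\mathbb R$, $|b(r^2-z)|\simeq|p|$, and $p=b(r^2-z)+O((r-\kappa)^2)$. Hence $\tilde\psi/p$ differs from $\tilde\psi/(b(r^2-z))$ by a bounded multiplier. This difference is harmless because $W_i\le1$.

Split $\tilde\psi(|\xi|)$ into finitely many smooth pieces $\eta$, each supported in $\{\xi_1\ge c\}$ after a rotation. Write $\xi=(\xi_1,\xi')$, and let $\zeta^2=z-|\xi'|^2$ with $\operatorname{Re}\zeta>0$. Then
$$\frac{\eta}{|\xi|^2-z}=\frac{\eta}{\xi_1+\zeta}\cdot\frac1{\xi_1-\zeta}.$$
In the variable $\xi_1$, the inverse Fourier transform of the first factor is bounded in $L^1$, and that of the second is bounded in $L^\infty$. Both bounds are uniform in $z$ and $\xi'$. So the multiplier maps $L^1_{x_1}L^2_{x'}$ to $L^\infty_{x_1}L^2_{x'}$. Its norm from $L^2(B_{R_1})$ to $L^2(B_{R_2})$ is therefore $\lesssim(R_1R_2)^{1/2}$. This proves (14).

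Finally, (14) says that the adjoint of $G*$ maps $W_2^{1/2}h_2$ to a function of $\mathcal K$ norm $\lesssim\|h_2\|_2$. Thus $|\langle G*F,W_2^{1/2}h_2\rangle|\lesssim\|F\|_{\mathcal K'}\|h_2\|_2$, which is the second estimate. ∎

## 4. Small solutions are admissible potentials

Define
$$Z(f)=\|\mathbf 1_{t\ge0}\,e^{tB}\Lambda f\|_{\mathcal V},\qquad\|f\|_\varepsilon=\|f\|_X+Z(f).$$
By translation invariance and monotonicity, $Z(e^{sB}f)\le Z(f)$ for $s\ge0$.

**Lemma 5.** One has
$$Z(f)\lesssim\varepsilon^{-1}\|\Lambda f\|_{\dot H^{-1}\cap L^2},\qquad Z(f)\lesssim\|f\|_{W^{3,1}(\mathfrak h_-)}.\tag{15}$$
If $\Pi g=0$, then $Z(g)\lesssim\varepsilon\|g\|_{W^{4,1}(\mathfrak h_-)}$.

*Proof.* The Fourier transform of $e^{tB}\Lambda f$ has $\mathfrak h_+$ norm $\lesssim e^{-ct|\xi|^2}|\widehat{\Lambda f}|$. The first bound follows from this, (9) and $H^1\subset L^3$.

For the other bounds, take a homogeneous Littlewood–Paley decomposition $f=\sum_Nf_N$, where $\hat f_N$ is supported in $N/2\le|\xi|\le2N$. Only $N\le r_0/(8\varepsilon)$ contribute. Let $\eta\in C_c^\infty((1/4,4))$ equal $1$ on $[1/2,2]$. Then
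$$e^{tB}\Lambda f_N=\sum_j\Theta_{j,N}(t)*_x(m_{j,N}f_N),$$
where $m_{j,N}$ is the multiplier $\eta(|\xi|/N)P_j(\varepsilon\xi)$, and $\Theta_{j,N}(t)$ is the kernel of the multiplier $\eta(|\xi|/N)\phi(\varepsilon|\xi|)e^{t\lambda_j(\varepsilon|\xi|)/\varepsilon^2}$.

By smoothness of $P_j$, the kernel of $m_{j,N}:\mathfrak h_-\to\mathfrak h_+$ has $L^1$ norm $O(1)$. The kernel of $m_{j,N}(1-\Pi)$ has $L^1$ norm $O(\varepsilon N)$.

Write $\lambda_j(r)=ic_jr-r^2q(r)$, with $q$ smooth and $\operatorname{Re}q\ge c>0$. The functions
$$b_t(r)=\eta(r)\phi(\varepsilon Nr)e^{-tN^2r^2q(\varepsilon Nr)}$$
are bounded in $C_c^\infty$, uniformly in $t\ge0$, $N$ and $\varepsilon$. With $y=N|x|$ and $s=c_jNt/\varepsilon$, integration by parts gives
$$|\Theta_{j,N}(t,x)|=\frac{N^3}{2\pi^2}\Big|\int b_t(r)e^{isr}\frac{\sin ry}{ry}\,r^2dr\Big|\lesssim N^2\cdot\frac{N}{\langle y\rangle\langle y-|s|\rangle^2}.$$

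If $c_j\neq0$, the last fraction is a bounded multiple of a weight of type (A) with $R=1/N$. If $c_j=0$, it is $\lesssim\sum_{n\ge0}4^{-n}W_n$, where $W_n$ has type (S) with $R=2^n/N$. In both cases $\|\mathbf 1_{t\ge0}\Theta_{j,N}\|_{\mathcal V}\lesssim N^2$. Minkowski's inequality gives
$$Z(f)\lesssim\sum_NN^2\|f_N\|_{L^1(\mathfrak h_-)},\qquad Z(g)\lesssim\varepsilon\sum_NN^3\|g_N\|_{L^1(\mathfrak h_-)}.$$
Now use $\|f_N\|_{L^1}\lesssim\langle N\rangle^{-m}\|f\|_{W^{m,1}}$. ∎

This proves (3). It also shows that, for a Fourier multiplier $m$,
$$\|m(\xi)\|_{\mathfrak h\to\mathfrak h}\lesssim\min(1,\varepsilon|\xi|)\quad\Longrightarrow\quad\|mf\|_\varepsilon\lesssim\|f\|_X.\tag{16}$$

On a time interval, define
$$\begin{aligned}\|f\|_{\mathcal E}&=\sup_t\|f(t)\|_\varepsilon+\|f\|_{L^2Y_+}+\varepsilon^{-1}\|(1-\Lambda)f\|_{L^2X_+}+\|f\|_{\mathcal V},\\ \|g\|_{\mathcal F}&=\|g\|_{L^2X_-}+\|g\|_{L^1W^{4,1}(\mathfrak h_-)}.\end{aligned}$$
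By (7),
$$\|\Gamma(f_1,f_2)\|_{\mathcal F}\lesssim\|f_1\|_{\mathcal E}\|f_2\|_{\mathcal E}.\tag{17}$$

**Proposition 6.** There is $C_0\ge1$ such that every solution of
$$\partial_tf=Bf+\varepsilon^{-1}g,\qquad\Pi g=0,\tag{18}$$
on an interval with left endpoint $t_0$ satisfies $\|f\|_{\mathcal E}\le C_0(\|f(t_0)\|_\varepsilon+\|g\|_{\mathcal F})$.

*Proof.* Apply Lemma 3 with $b=0$ to $(1-\Lambda)f$. By (8), each component $u$ of $\widehat{\Lambda f}$ solves a scalar equation with damping $\gtrsim|\xi|^2$ and forcing $O(|\xi||\hat g|_-)$. Hence
$$\|u\|_{L^\infty_t}+|\xi|\|u\|_{L^2_t}\lesssim|u(t_0)|+\|\hat g\|_{L^2\mathfrak h_-}.$$
Integrating the squares in $\xi$ gives
$$\|f\|_{L^\infty X}+\|f\|_{L^2Y_+}+\varepsilon^{-1}\|(1-\Lambda)f\|_{L^2X_+}\lesssim\|f(t_0)\|_X+\|g\|_{L^2X_-}.\tag{19}$$
By (9), this also bounds $\|(1-\Lambda)f\|_{\mathcal V}$. Duhamel's formula gives
$$\sup_tZ(f(t))+\|\Lambda f\|_{\mathcal V}\le2Z(f(t_0))+2\varepsilon^{-1}\int Z(g(s))\,ds.$$
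Lemma 5 completes the proof. ∎

From now on $\delta>0$ is a sufficiently small constant, independent of $\varepsilon$. By (17), Proposition 6 and the contraction principle, every datum with $\|f_0\|_\varepsilon\le2\delta$ has a global solution of (1). It satisfies $\|f\|_{\mathcal E}\le2C_0\|f_0\|_\varepsilon$, and $f_0\mapsto f$ is Lipschitz into $\mathcal E$. Uniqueness follows from (7) and (19) on short time intervals. The set
$$\mathcal O_\varepsilon=\Big\{f_0:\ \|f_0\|_\varepsilon<\delta,\ \ \sup_{t\ge0}\|f(t)\|_\varepsilon<\delta\Big\}$$
is therefore open and forward invariant. It contains the ball of radius $\delta/(3C_0)$.

## 5. Estimates at the rate $\gamma$

Let $G(t)=e^{tA}Q$ for $t\ge0$, and $G(t)=-e^{tA}P$ for $t<0$. For $g\in L^2X_-$ define $\mathcal Gg=\varepsilon^{-1}G*g$, frequency by frequency. It solves $\partial_tw=Aw+\varepsilon^{-1}g$. Put
$$\begin{aligned}\|w\|_{\mathcal S}&=\sup_t\|w(t)\|_\varepsilon+\varepsilon^{-1}\|(1-\Sigma)w\|_{L^2X_+}+\varepsilon^{-4}\|\Sigma w\|_{\mathcal K},\\ \|g\|_{\mathcal N}&=\|g\|_{L^2X_-}+\|g\|_{L^{4/3}L^{3/2}(\mathfrak h_-)}+\varepsilon^{-5}\|\Sigma g\|_{\mathcal K'}.\end{aligned}$$
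Elements of the Banach space $\mathcal S$ are continuous in $X$, except that on $\mathbb R$ we allow a jump at $t=0$. Elements of $\mathcal N$ are required to satisfy $\Pi g=0$.

We use three simple facts.

* On the range of $\Sigma$, the norms of $X$ and $X_\pm$ are comparable to $\varepsilon^{-4}\|\cdot\|_{L^2}$.
* The multipliers $\Sigma$ and $(\tilde\psi P_j)(\varepsilon\xi)$ have kernels of $L^1$ norm $O(1)$, as operators $\mathfrak h_-\to\mathfrak h_+$.
* For fixed $\varepsilon$ and a fixed compact time interval, both $\mathcal E$ and $\mathcal S$ are equivalent to $L^\infty X\cap L^2X_+$.

**Proposition 7.** One has $\|G(\cdot)f_0\|_{\mathcal S}\lesssim\|f_0\|_\varepsilon$ and $\|\mathcal Gg\|_{\mathcal S}\lesssim\|g\|_{\mathcal N}$. Both functions tend to $0$ in $X$ as $t\to+\infty$.

*Proof.* Where $\psi\ne1$, we have $|\operatorname{Re}\lambda_j+\beta|\ge c$. So Lemma 3 bounds the $(1-\Sigma)$ parts in $L^\infty X$, and in $L^2X_+$ with the required factor $\varepsilon^{-1}$. These parts tend to zero at each frequency, and hence in $X$ by dominated convergence.

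For the $\Sigma$ parts, write
$$\Sigma\mathcal Gg=\varepsilon^{-1}\sum_j(\tilde\psi P_j)\,(G_j*\Sigma g),$$
and similarly for $\Sigma G(t)f_0$. Proposition 4 gives the $\mathcal K$ bounds, hence the $L^\infty X$ bounds, and the decay of $\Sigma\mathcal Gg$. The decay of $\Sigma G(t)f_0$ follows from dominated convergence.

It remains to bound $Z$. By Lemma 3 and (8),
$$|\widehat{\Lambda\mathcal Gg}(t,\xi)|\lesssim\varepsilon|\xi|\,\|\hat g(\cdot,\xi)\|_{L^2\mathfrak h_-}.$$
So (15) gives $Z(\mathcal Gg(t))\lesssim\|g\|_{L^2X_-}$.

Finally, $\Lambda G(t)=0$ for $t\ge0$. For $t<0$,
$$-\Lambda G(t)=e^{\gamma t}\Lambda+e^{\gamma t}(e^{tB}-1)\Lambda.$$
The last symbol is $O(\varepsilon|\xi|)$, because $e^{\beta s}|e^{s\lambda_j}-1|\le|s\lambda_j|e^{-c|s|}$ for $s<0$ on $\operatorname{supp}\phi$. By (15), $Z(G(t)f_0)\lesssim Z(f_0)+\|f_0\|_X$. ∎

**Lemma 8.** Let $a(t)$ be a bounded scalar function that vanishes outside an interval $I$. Then
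$$\|a\Gamma(f,w)\|_{\mathcal N}\lesssim\|a\|_\infty\|f\|_{\mathcal E(I)}\|w\|_{\mathcal S(I)},\qquad\|a\Gamma(f,f)\|_{\mathcal N}\lesssim\|a\|_\infty\|f\|_{\mathcal E(I)}^2.$$

*Proof.* We may take $a=\mathbf 1_I$. For a function $u$ put
$$[u]=\|u\|_{L^\infty X}+\varepsilon^{-1}\|u\|_{L^2X_+}.$$
By (7), the norm of $\Gamma(f,u)$ in $X_-\cap L^1_x(\mathfrak h_-)$ is $\lesssim\|f\|_{\mathcal E}[u]$ in $L^2_t$, and $\lesssim\varepsilon\|f\|_{\mathcal E}[u]$ in $L^1_t$. Interpolation bounds the $L^{4/3}L^{3/2}$ norm. Also $\varepsilon^{-5}\|\Sigma g\|_{\mathcal K'}\lesssim\varepsilon^{-1}\|g\|_{L^1X_-}$ by (9). Hence
$$\|\Gamma(f,u)\|_{\mathcal N}\lesssim\|f\|_{\mathcal E}[u].\tag{20}$$
Only the $L^\infty Y\cap L^2Y_+$ norm of $f$ is used here.

For the first claim, apply (20) to $u=(1-\Sigma)w$. For the remaining part, (6), (7) and (9) give
$$\begin{aligned}\|\Gamma(f,\Sigma w)\|_{L^2X_-}&\lesssim\|f\|_{L^2Y_+}\|w\|_{L^\infty X},\\ \|\Gamma(f,\Sigma w)\|_{L^{4/3}L^{3/2}(\mathfrak h_-)}&\lesssim\|f\|_{L^2L^3(\mathfrak h_+)}\|\Sigma w\|_{\mathcal K},\\ \varepsilon^{-5}\|\Sigma\Gamma(f,\Sigma w)\|_{\mathcal K'}&\lesssim\varepsilon^{-5}\big\||f|_+|\Sigma w|_+\big\|_{\mathcal K'}\le\|f\|_{\mathcal V}\,\varepsilon^{-4}\|\Sigma w\|_{\mathcal K}.\end{aligned}$$

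For the second claim, write
$$\Gamma(f,f)=\Gamma(f+\Lambda f,(1-\Lambda)f)+\Gamma(\Lambda f,\Lambda f).$$
The first term is covered by (20). The second is annihilated by $\Sigma$, since $2r_1<\min\operatorname{supp}\psi$. Its other two norms are bounded by (7) and interpolation, as above. ∎

## 6. Invariance and tracking

### 6.1. Truncation

Choose $K_\varepsilon$ with $\|\cdot\|_\varepsilon\le K_\varepsilon\|\cdot\|_X$, and put
$$n(f)^2=\inf_g\big(\|g\|_\varepsilon^2+K_\varepsilon^2\|f-g\|_X^2\big).$$
Then $n$ is a norm, and $\tfrac12\|f\|_\varepsilon^2\le n(f)^2\le\|f\|_\varepsilon^2$. As the Moreau envelope of a continuous convex function on a Hilbert space, $n^2$ has a Lipschitz gradient [Mo].

Let $\chi_0$ be smooth, with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
$$\chi(f)=\chi_0(n(f)^2/\delta^2),\qquad\Gamma_\chi(f)=\chi(f)\Gamma(f,f).$$
The function $\chi$ is $C^{1,1}$, and it is $O(1/\delta)$-Lipschitz for $\|\cdot\|_\varepsilon$. It equals $1$ for $\|f\|_\varepsilon\le\delta$. Both $\chi$ and $D\chi$ vanish for $\|f\|_\varepsilon\ge2\delta$. The *truncated equation* is (18) with $g=\Gamma_\chi(f)$.

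Call a curve $f$ on an interval $I$ *tame* if, for every $t_0\in I$,
$$\|f(t_0)\|_\varepsilon<2\delta\quad\Longrightarrow\quad\|f\|_{\mathcal E(I\cap[t_0,\infty))}\le3C_0\delta.$$
By Fatou's lemma, tameness is preserved under local convergence in $L^\infty X\cap L^2X_+$.

**Lemma 9.**

1. A solution of (18) with $\|g\|_{\mathcal F}\le\delta$ is tame.
2. If $f$ is tame, then $\|\Gamma_\chi(f)\|_{\mathcal F}\le\delta/2$.
3. If $f_1,f_2$ are tame, then
$$\|e^{\gamma t}(\Gamma_\chi(f_1)-\Gamma_\chi(f_2))\|_{\mathcal N}\lesssim\delta\,\|e^{\gamma t}(f_1-f_2)\|_{\mathcal S}.$$

*Proof.* Part 1 is Proposition 6.

For a tame curve $f$, let $I_f$ be the union of the intervals $I\cap[t_0,\infty)$ with $\|f(t_0)\|_\varepsilon<2\delta$. Then $\|f\|_{\mathcal E(I_f)}\le3C_0\delta$, and $\chi(f)=0$ outside $I_f$. So (17) gives $\|\Gamma_\chi(f)\|_{\mathcal F}\lesssim\delta^2$. This proves part 2.

For part 3, the intervals $I_{f_1}$ and $I_{f_2}$ are nested, say $I_{f_2}\subset I_{f_1}$. With $w=e^{\gamma t}(f_1-f_2)$, the function to be estimated is
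$$e^{\gamma t}\big(\chi(f_1)-\chi(f_2)\big)\Gamma(f_1,f_1)+\chi(f_2)\Gamma(f_1+f_2,w).$$
The scalar factor in the first term vanishes outside $I_{f_1}$ and is $O(\|w\|_{\mathcal S}/\delta)$. The second term vanishes outside $I_{f_2}$, where both curves have $\mathcal E$ norm $O(\delta)$. Apply Lemma 8. ∎

### 6.2. The invariant graph

For $p\in PX$, consider on $(-\infty,0]$ the equation
$$e^{\gamma t}f=e^{tA}p+\mathcal G\big[\mathbf 1_{t<0}\,e^{\gamma t}\Gamma_\chi(f)\big].\tag{21}$$
The tame curves with $e^{\gamma t}f\in\mathcal S$ form a complete metric space that contains $0$. For such a curve $f$, the right side of (21), multiplied by $e^{-\gamma t}$, solves (18) with $g=\Gamma_\chi(f)$. It is therefore tame, by parts 1 and 2 of Lemma 9.

By Proposition 7 and part 3, this defines a self-map with Lipschitz constant $O(\delta)$. Let $f^p$ be its fixed point. Then $Pf^p(0)=p$. Put $h(p)=Qf^p(0)$. We have $h(0)=0$ and
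$$\|e^{\gamma t}(f^p-f^q)\|_{\mathcal S}\lesssim\|p-q\|_\varepsilon,\qquad\|h(p)-h(q)\|_\varepsilon\lesssim\delta\|p-q\|_\varepsilon.\tag{22}$$
Note that $P$ is uniformly bounded for $\|\cdot\|_\varepsilon$, since $\Lambda P=\Lambda$. Define
$$\mathcal M_\varepsilon=\{p+h(p):p\in PX\}\cap\mathcal O_\varepsilon.$$

Call $f$ a *history* if it is a tame solution of the truncated equation on some $(-\infty,t_1]$ and $e^{\gamma t}f\in\mathcal S$.

*Every history with $t_1=0$ equals $f^p$, where $p=Pf(0)$.* Indeed, the difference $z$ of the two sides of (21) is a bounded solution of $\partial_tz=Az$ with $Pz(0)=0$. Hence $Pz=0$. Moreover $Qz(t)=e^{(t-s)A}Qz(s)$ for $s<t$. As $s\to-\infty$, this tends to zero on every set of frequencies at positive distance from the spheres $\varepsilon|\xi|=\kappa_j$. So $z=0$.

Restrictions and time translates of histories are histories. Therefore every value of a history lies on the graph of $h$.

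Now let $f_0=f^p(0)\in\mathcal M_\varepsilon$. Continue $f^p$ to $(-\infty,t_1]$ by the solution of (1). That solution is tame and stays in the region where $\chi=1$. By Lemma 9, the forcing of the continued curve has $\mathcal F$ norm at most $\delta/2+\delta/2$. So the continued curve is tame, and it is a history. Thus **$\mathcal M_\varepsilon$ is forward invariant.**

Applying (22) to translates of two such histories shows that any two solutions on $\mathcal M_\varepsilon$ satisfy
$$\|f_1(0)-f_2(0)\|_\varepsilon\lesssim e^{\gamma t}\|f_1(t)-f_2(t)\|_\varepsilon,\qquad t\ge0.\tag{23}$$

### 6.3. Tracking

Let $f$ solve (1) with $\|f_0\|_\varepsilon\le\delta_1$, where $\delta_1$ is a small multiple of $\delta$. The curve $f^\circ=\mathbf 1_{t\ge0}f$ is tame on $\mathbb R$. We look for a tame $\bar f$ with $e^{\gamma t}(\bar f-f^\circ)\in\mathcal S(\mathbb R)$ and
$$e^{\gamma t}(\bar f-f^\circ)=-G(t)f_0+\mathcal G\big[e^{\gamma t}\big(\Gamma_\chi(\bar f)-\Gamma_\chi(f^\circ)\big)\big].$$

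The jump of $-G(t)f_0$ at $t=0$ is $-f_0$, which cancels the jump of $f^\circ$. So the associated map sends a tame $\bar f$ to a solution of (18) on all of $\mathbb R$, with $g=\Gamma_\chi(\bar f)$. This solution is tame. As before, the map is a contraction. Its fixed point solves the truncated equation and satisfies
$$\|e^{\gamma t}(\bar f-f^\circ)\|_{\mathcal S}\lesssim\|f_0\|_\varepsilon.\tag{24}$$

The restriction of $\bar f$ to $t\le0$ is a history. For $t\ge0$ we have $\|\bar f(t)\|_\varepsilon\lesssim\delta_1$. If $\delta_1/\delta$ is small, it follows that $\bar f$ solves (1) for $t\ge0$ and lies on $\mathcal M_\varepsilon$.

Proposition 7 gives $e^{\gamma t}(\bar f-f)\to0$. By (23), no other solution on $\mathcal M_\varepsilon$ has this property.

## 7. The graph is $C^1$

In this section $\varepsilon$ is fixed.

**Away from equilibrium.** Let $p\ne0$ and $f=f^p$. We claim that $f$ is unbounded in $X$.

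Suppose it is bounded. Consider the solutions of (18) that vanish for $t\le-n$ and have forcing $\mathbf 1_{t>-n}\Gamma_\chi(f)$. By Proposition 6, they form a Cauchy sequence in $\mathcal E((-\infty,0])$. Their limit differs from $f$ by a bounded solution of $\partial_tz=Bz$ on $(-\infty,0]$. Such a solution is zero, because $e^{tB}$ decays exponentially on every set of frequencies bounded away from $0$. Hence
$$\|f\|_{\mathcal E}\le C_0\|\Gamma_\chi(f)\|_{\mathcal F}.$$
The right side is at most $C_0\delta$, and it is also $\lesssim\|f\|_{\mathcal E}^2$. So $f=0$, a contradiction.

Choose $T$ with $\|f^p(-T)\|_\varepsilon>3C_0\delta$. By (22), the same inequality holds for all $q$ near $p$. Tameness then forces $\|f^q(t)\|_\varepsilon\ge2\delta$, and so $\Gamma_\chi(f^q(t))=0$, for all $t\le-T$. Thus $w=e^{\gamma t}f^q$ solves (21) as an equation in $\mathcal S([-T,0])$.

On this space the right side of (21) is $C^1$ in $(q,w)$. This follows from Lemma 8, the equivalence of norms on compact intervals, and $\chi\in C^{1,1}$. Its derivative in $w$ at $f=f^p$ is
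$$\dot w\mapsto\mathcal G\big[(D\chi(f)\dot w)\,\Gamma(f,f)+2\chi(f)\Gamma(f,\dot w)\big].$$
By Lemma 8 this operator has norm $O(\delta)$, uniformly in $\varepsilon$ and $T$. The implicit function theorem and (22) show that $h$ is $C^1$ near $p$.

**At equilibrium.** It suffices to show that the Lipschitz constant of $h$ on the ball of radius $\varrho$ tends to $0$ as $\varrho\to0$. Constants may now depend on $\varepsilon$.

For $p,q$ in that ball, we have
$$h(p)-h(q)=\mathcal Gg(0),\qquad g=\mathbf 1_{t<0}\,e^{\gamma t}\big(\Gamma_\chi(f^p)-\Gamma_\chi(f^q)\big),\qquad\|g\|_{\mathcal N}\lesssim\|p-q\|_\varepsilon.$$
Fix $T\ge1$ and split $g$ at time $-T$.

On $[-T,0]$, both curves have $\mathcal E$ norm at most $C_T\varrho$, by (22). For small $\varrho$ we have $\chi=1$ there. By Lemma 8, this interval contributes at most $C_T\varrho\|p-q\|_\varepsilon$.

Consider the contribution of $t<-T$. Its $(1-\Sigma)$ part is $O(e^{-cT}\|g\|_{\mathcal N})$. Split its $\Sigma$ part according to $j$ and the dyadic shells $\mu\le\varepsilon|\xi|-\kappa_j<2\mu$, with $\mu\le1$. By the dual of (11), each piece has norm
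$$\lesssim\int_{-\infty}^{-T}e^{c\mu s}\mu^{1/3}\|g(s)\|_{L^{3/2}(\mathfrak h_-)}\,ds\lesssim\mu^{1/12}e^{-c\mu T}\|g\|_{\mathcal N}.$$

Summing over $\mu$, the Lipschitz constant is at most $C_T\varrho+O(T^{-1/12})$. Let $\varrho\to0$ and then $T\to\infty$. We conclude that $h\in C^1(PX;X)$ and $Dh(0)=0$. In particular, $\mathcal M_\varepsilon$ is tangent at $0$ to the slow spectral subspace $PX$.

## 8. Completion of the proofs

### Hydrodynamic coordinates, and parts (a) and (b)

The symbol of $\pi-P$ has norm at most $1/2$ and is $O(\varepsilon|\xi|)$. By (16), both $\pi$ and $J=(1+\pi-P)^{-1}$ are uniformly bounded for $\|\cdot\|_\varepsilon$.

The operator $1+\pi-P$ agrees with $\pi$ on $PX$. The symbols of $P$ and $\pi$ have the same finite rank. So $J$ maps $\pi X$ onto $PX$ and inverts $\pi$ there.

For $U\in\pi X$, the equation $\pi(p+h(p))=U$ is therefore equivalent to
$$p=JU-J\pi h(p).$$
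By (22), the right side is a contraction in $p$. The solution $p(U)$ is $C^1$ and uniformly Lipschitz. Put
$$\Phi_\varepsilon(U)=p(U)+h(p(U)).$$
Its image is the whole graph of $h$, and $\pi\Phi_\varepsilon=\mathrm{id}$. It commutes with translations, because every step of the construction does.

A solution on $\mathcal M_\varepsilon$ satisfies $f=\Phi_\varepsilon(\pi f)$. Since $\pi L=0$ and $\pi\Gamma=0$, the function $U=\pi f$ solves (4). The operator $\pi\,v\cdot\nabla_x$ is bounded on $X$. So (4) is a Lipschitz differential equation and has unique solutions. This proves (a).

Part (b) follows from Section 6.3. For the second term in (5), use (24) and
$$f-\Phi_\varepsilon(\pi f)=(f-\bar f)+\big(\Phi_\varepsilon(\pi\bar f)-\Phi_\varepsilon(\pi f)\big).$$

### Part (c)

We start a true solution from the formal series at time $-\varepsilon^{3/2}$. This time is short enough for the series to remain accurate. It is also long enough for (b) to bring the solution very close to $\mathcal M_\varepsilon$.

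Let $\mathcal A$ be the space of Schwartz functions of $x$ with values in $\mathfrak h^\infty$. By Section 2, all the operations that define the $\mathsf F_n$ preserve $\mathcal A$. In the variable $s=t/\varepsilon^2$, solve
$$\partial_s\mathsf U=-\varepsilon\,\Pi(v\cdot\nabla\mathsf F[\mathsf U]),\qquad\mathsf U(0)=U,$$
as a formal power series in $\varepsilon$. Write $\mathsf F[\mathsf U(s)]=\sum_l\varepsilon^la_l(s)$.

By induction, $a_l$ is a polynomial in $s$ of degree at most $l$, with coefficients in $\mathcal A$. Also $a_0=U$ and $a_l(0)=\mathsf F_l[U]$. By (2), the series formally solves
$$\partial_sa=La+\varepsilon\big(\Gamma(a,a)-v\cdot\nabla a\big).$$

Let $m=2n+5$ and $a=\sum_{l\le m}\varepsilon^la_l$. On $-\varepsilon^{-1/2}\le s\le0$, we have $a=U+O(\varepsilon^{1/2})$ in $\mathcal A$. The residual of $a$ in the last equation is $O(\varepsilon^{m/2})$ there. So, as a function of $t\in[-\varepsilon^{3/2},0]$, $a$ solves (1) with a residual that is $O(\varepsilon^{(m-1)/2})$ in $L^1_tX$.

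Let $f$ be the solution of (1) that equals $a$ at $t=-\varepsilon^{3/2}$. By (3), this datum has $\|\cdot\|_\varepsilon$ norm at most $\delta_1$ when $\varepsilon$ is small. Both $f$ and $a$ are $O(\delta_1)$ in $L^\infty X\cap L^2Y_+$.

Apply (19) to $f-a$, treating the residual by Minkowski's inequality. By (7), the term $\Gamma(f+a,f-a)$ can be absorbed. With (3), we obtain
$$\|f(0)-a(0)\|_\varepsilon\lesssim\varepsilon^{-1}\|f(0)-a(0)\|_X=O(\varepsilon^{(m-3)/2})=O(\varepsilon^{n+1}).$$
By (5),
$$\|f(0)-\Phi_\varepsilon(\pi f(0))\|_\varepsilon\lesssim e^{-\beta/\sqrt\varepsilon}.$$
Since $\pi a(0)=\pi U$ and $\Phi_\varepsilon\circ\pi$ is uniformly Lipschitz, $\|a(0)-\Phi_\varepsilon(\pi U)\|_\varepsilon=O(\varepsilon^{n+1})$. Finally,
$$a(0)=\sum_{l\le n}\varepsilon^l\mathsf F_l[U]+O(\varepsilon^{n+1}).$$
This completes the proof of Theorem 1. ∎

### Proof of Proposition 2

Suppose that $\Psi$ exists. By Section 4, the solution map of (1) is differentiable at $0$, with derivative $e^{tB}$. Differentiating the invariance relation gives
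$$e^{tB}D\Psi(0)=D\Psi(0)\,\Pi e^{tB}D\Psi(0).$$

The operator $D\Psi(0)$ is bounded and commutes with translations. So it is a Fourier multiplier with bounded symbol. For almost every $k=\varepsilon\xi$, the range of this symbol is a five-dimensional space invariant under $e^{tL_k}$. On this space $|e|\le C'|\Pi e|$, with $C'$ independent of $k$.

The space contains a unit eigenvector $e$ of $L_k$, which satisfies $(\lambda+\nu+ik\cdot v)e=Ke$. Outside the slab
$$\{v:\ |\operatorname{Im}\lambda+k\cdot v|\le|k|^{1/2}\},$$
this equation shows that $e$ has $L^2$ norm $O(|k|^{-1/2})$. The slab has width $2|k|^{-1/2}$, so unit vectors of $\ker L$ have $L^2$ norm $O(|k|^{-1/4})$ on it. Therefore $|\Pi e|\lesssim|k|^{-1/4}$. For large $|k|$ this contradicts $1\le C'|\Pi e|$. ∎
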